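\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Kres}{\widetilde{K}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title[Jacobians isogenous to a power of an elliptic curve]{On Jacobians isogenous to a power of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

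\begin{abstract}
  We show that a curve whose Jacobian is isogenous to a power of an elliptic curve with
  transcendental $j$-invariant has genus below an absolute constant, whatever the characteristic
  and the degree of the isogeny. For an elliptic curve $E$ over a number field whose $j$-invariant
  has a pole above $p$, we show that only finitely many powers of $E$ are geometrically prime-to-$p$
  isogenous to a Jacobian.

  In both cases the curve is a Mumford curve whose periods are roots of powers of the Tate
  parameter. Galois conjugation of the periods bounds the valence of its dual graph, and a study of
  coverings of annuli then bounds the genus.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

Let $C$ be a smooth, projective, connected curve of genus $g$ over an algebraically closed field and
let $J$ be its Jacobian. Our main result reads as follows.

\begin{theorem}[Powers of a transcendental elliptic curve]\label{theorem1}
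  There is an absolute constant $B$ with the following property. If $J$ is isogenous to $E^g$ for an
  elliptic curve $E$ whose $j$-invariant is transcendental over the prime field, then $g\leq B$.
\end{theorem}

The constant is effective. It is the same in all characteristics, including $2$ and $3$, and the
isogeny may be inseparable. Some condition on $j$ is needed in positive characteristic, since the
Hermitian curves have unbounded genus and their Jacobians are isogenous to powers of a
supersingular elliptic curve.

Ekedahl and Serre \cite{ES} asked whether the genus of a complex curve is bounded if its Jacobian
is isogenous to a product of elliptic curves. The question is open, and the largest known example,
due to Auffarth \cite{Auffarth}, has genus $1777$. Theorem (\ref{theorem1}) settles the
corresponding question, in every characteristic, for powers of an elliptic curve with
transcendental $j$-invariant.

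Over a fixed finite field the genus is bounded by a theorem of Serre \cite{Serre97}, which was made
explicit by Elkies, Howe and Ritzenthaler \cite{EHR}. Kukulies \cite{Kukulies} treated the powers of
a non-isotrivial elliptic curve $E$ over a global function field. His bound depends on $E$, hence on
the characteristic, and on the degree of the extension over which the curve and the isogeny are
defined. Over number fields, Chen, Lu and Zuo \cite{CLZ} obtained bounds which likewise depend on
the field of definition. The fields of definition of the Abelian varieties isogenous to $E^g$ have
unbounded degree, so none of these results gives a bound over the algebraic closure.

In characteristic zero, Theorem (\ref{theorem1}) is known with $B=11$ by the work of Lu and Zuo
\cite{LuZuo}, see also de Gaay Fortman and Schreieder \cite{dGFS}. There it is a case of the
Coleman-Oort conjecture, of which J.~Chen \cite{Chen} has recently given a proof for $g\geq 1000$.
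These arguments use Hodge theory and the Miyaoka-Yau inequality, which fails in positive
characteristic. So the new content of Theorem (\ref{theorem1}) lies in characteristic $p$.

Our argument does not need a family of curves. Therefore it applies to algebraic $j$-invariants,
too, where the curves in question are isolated and the Coleman-Oort conjecture gives no bound for
their genus.

\begin{theorem}[Powers of an elliptic curve over a number field]\label{theorem2}
  Let $E$ be an elliptic curve over a number field whose $j$-invariant is not integral at some place
  above the prime $p$. There is a constant $B(E)$ such that $g\leq B(E)$ for every complex curve of
  genus $g$ whose Jacobian admits an isogeny $E^g\to J$ of degree prime to $p$.
\end{theorem}

There is no restriction here on the field of definition of the curve or on the size of the degree.
This is only a partial answer over $\overline{\Q}$: we prove nothing about isogenies of degree
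divisible by $p$, about integral $j$-invariants, or about products of non-isogenous elliptic curves.

The two theorems are proved together. At a pole of $j$ the curve $C$ is a Mumford curve, and each of
its periods is a root of a power of the Tate parameter of $E$. In particular, a period which is
congruent to $1$ is equal to $1$. This applies to the period between any two disjoint circuits of
the dual graph $\Gamma$. (A similar vanishing of periods between distant components, for complex
degenerations of compact type, is used in \cite[\S 3]{Chen}.)

We first bound the valence of $\Gamma$. Circuits through a common vertex have cross ratios as
periods, and a matrix of cross ratios is an entrywise quotient of two matrices of small rank.
Multiplying a bounded number of Galois conjugates of this matrix produces an invertible diagonal
matrix of bounded rank. Hence there are few such circuits.

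Next, the theta function attached to a circuit is single-valued away from that circuit. If the
valence is bounded and $g$ is large, it exhibits a part of $C$ with many circuits as a covering of
bounded degree of an annulus. We show by induction on the degree that such coverings do not exist.
As in the Castelnuovo-Severi inequality, the point is to find two independent functions of small
degree on them.


\section{Mumford curves and their periods}

Let $K$ be an algebraically closed, spherically complete non-archimedean field with
$|K^*|=\R_{>0}$. We denote its valuation ring by $K^\circ$ and its residue field by $\Kres$. Every
field with a non-archimedean absolute value embeds into such a field. Curves over $K$ are regarded
as Berkovich spaces; for their structure and for finite morphisms between them we refer to
\cite{BPR} and \cite{ABBR}.

Let $C/K$ be a Mumford curve of genus $g\geq 2$. The dual graph $\Gamma$ of its stable reduction is
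a metric graph whose vertices have valence at least $3$. It is embedded in $C$, the complement is a
disjoint union of open discs, and there is a retraction $\tau: C\to\Gamma$. Each vertex $v$ carries
a projective line over $\Kres$, on which the half-edges at $v$ are distinct points. A function of
absolute value at most $1$ at $v$ has a {\it reduction at $v$}, which is a rational function on this
line.

A {\it circuit} is a simple closed curve in $\Gamma$. We put $H=H_1(\Gamma,\Z)$ and write
$x_e:H\to\Z$ for the coefficient of an oriented edge $e$ of length $\ell(e)$. Let
$\Omega\subset\bP^1$ be the universal covering of $C$.

\begin{theorem}[Uniformization of the Jacobian]\label{uniformization}
  For each $\gamma\in H$ there is an invertible function $u_\gamma$ on $\Omega$, well defined and
  multiplicative in $\gamma$ up to constants, such that the following holds.
  \begin{enumerate}
    \item If $\gamma$ is an oriented circuit, then
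      $$ \frac{u_\gamma(z)}{u_\gamma(z')}=\prod_L\frac{(z-a_L)(z'-b_L)}{(z-b_L)(z'-a_L)} $$
      where $L$ runs through the lines in $\Omega$ above $\gamma$, and $a_L$, $b_L$ are the forward
      and the backward end of $L$.
    \item A deck transformation of class $\gamma'\in H$ multiplies $u_\gamma$ by a constant
      $Q(\gamma,\gamma')$. The pairing $Q:H\times H\to K^*$ is symmetric and bimultiplicative, and
      $$ S(\gamma,\gamma'):=-\log|Q(\gamma,\gamma')|=\sum_e\ell(e)\,x_e(\gamma)\,x_e(\gamma'). $$
    \item The Jacobian of $C$ is the quotient of the torus $\Hom(H,\Gm)$ by the lattice $H$,
      embedded via $Q$. Its principal polarization is given by the identity of $H$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  This is due to Manin and Drinfeld \cite{MD}, see also \cite{GvdP}.
\end{proof}

The product formula gives the leading terms of the functions $u_\gamma$.

\begin{proposition}[Leading terms]\label{leading}
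  Let $\gamma$ be an oriented circuit.
  \begin{enumerate}
    \item At a vertex on $\gamma$, a suitable multiple of $u_\gamma$ reduces to a function of degree
      one. Its zero is the outgoing and its pole is the incoming half-edge of $\gamma$.
    \item If the path from $z$ to $z'$ in $\Omega$ has distance at least $t>0$ from all lines above
      $\gamma$, then $|u_\gamma(z)/u_\gamma(z')-1|\leq e^{-t}$.
    \item Let $v$ be a vertex of distance at least $t>0$ from $\gamma$, let $|\varpi|=e^{-t}$ and
      scale $u_\gamma$ so that $|u_\gamma-1|\leq e^{-t}$ at $v$. Up to a constant, the reduction of
      $(u_\gamma-1)/\varpi$ at $v$ is a sum of functions of degree one, with one summand for each
      path of length $t$ from $v$ to $\gamma$. The pole of the summand is the first half-edge of the
      path.
    \item Let $\gamma'$ be an oriented circuit having no edge in common with $\gamma$. Then
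      $Q(\gamma,\gamma')$ is a unit with reduction
      $$ \prod_{v\in\gamma\cap\gamma'}\frac{(a'_v-a_v)(b'_v-b_v)}{(a'_v-b_v)(b'_v-a_v)} $$
      where $a_v,b_v$ are the outgoing and incoming half-edges of $\gamma$ at $v$, and $a'_v,b'_v$
      are those of $\gamma'$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  If the path from $z$ to $z'$ has distance $t'>0$ from $L$, then the cross ratio belonging to $L$
  differs from $1$ by an element of absolute value $e^{-t'}$. This gives (2). Since the lines above
  a circuit are disjoint, it also gives (1).

  For (3), choose the coordinate $z$ such that a point above $v$ is the Gauss point and $\infty$
  lies in a direction which is not a half-edge. The lines at distance exactly $t$ correspond to the
  paths in the statement. Such a line contributes the factor $1+(b_L-a_L)/(z-b_L)$ with
  $|b_L-a_L|=e^{-t}$, and the other factors are closer to $1$.

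  For (4), continue $u_\gamma$ along $\gamma'$. By (2) its reduction stays constant outside
  $\gamma$, and by (1) it is multiplied by the stated cross ratio at each common vertex.
\end{proof}

\begin{definition}[Discrete periods]
  The curve $C$ has {\it discrete periods} if $|Q(\gamma,\gamma')-1|<1$ implies
  $Q(\gamma,\gamma')=1$.
\end{definition}

Assume that $C$ has discrete periods, let $\gamma$ be a circuit and let $U\subset C$ be a connected
open set which does not meet $\tau^{-1}(\gamma)$. By Proposition (\ref{leading})(2), a loop in $U$
multiplies $u_\gamma$ by a constant congruent to $1$, hence by $1$. So {\it $u_\gamma$ is a
single-valued function on $U$}. We always scale it to take the value $1$ at some $K$-point of $U$.
Then $|u_\gamma-1|<1$ on $U$.

Here is a first consequence. Two edges of a graph without bridges are {\it in series} if removing
both of them disconnects the graph.

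\begin{proposition}[Small cuts]\label{cuts}
  If $C$ has discrete periods, then $\Gamma$ has no bridge and no three edges in series.
\end{proposition}

\begin{proof}
  Both sides of a bridge contain circuits, and $Q=1$ between the two sides. So the Jacobian would
  split as a principally polarized Abelian variety, although its theta divisor is irreducible.

  Take a maximal set of edges in series and suppose that it has at least three elements. Removing it
  leaves a cyclic chain of connected graphs without bridges, in which every vertex lies on a
  circuit. Let $e$ be a shortest edge of the set, of length $t$. In the two adjacent graphs choose
  circuits $\gamma$ and $\gamma'$ through the endpoints of $e$, and let $v$ be the endpoint on
  $\gamma'$.

  Then $e$ is the only path of length at most $t$ between $\gamma'$ and $\gamma$. By Proposition
  (\ref{leading})(3), the reduction of $(u_\gamma-1)/\varpi$ at $v$ has degree one. But $u_\gamma$ is
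  single-valued near $\gamma'$, so by Proposition (\ref{leading})(2) this reduction takes the same
  value at the two half-edges of $\gamma'$. This is a contradiction.
\end{proof}


\section{Reduction to Mumford curves}

We now compute the periods of a Jacobian which is isogenous to a power of a Tate curve, together with
those of its Galois conjugates. The outcome is recorded in the following definition.

\begin{definition}[Balanced curves]\label{balanced}
  A Mumford curve $C$ is {\it $r$-balanced} if there are an integer $N\geq 1$ which is invertible in
  $\Kres$, integers $n_1,\ldots,n_r$ prime to $N$ with $n_1+\cdots+n_r\equiv 0 \pmod N$, and Mumford
  curves $C_1,\ldots,C_r$ with the same lattice $(H,S)$ as $C$, such that their period pairings
  $Q_1,\ldots,Q_r$ satisfy
  $$ Q(\gamma,\gamma')^N=1 \quad\textrm{and}\quad Q_i(\gamma,\gamma')=Q(\gamma,\gamma')^{n_i}
     \qquad\textrm{whenever } S(\gamma,\gamma')=0. $$
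\end{definition}

An $r$-balanced curve has discrete periods, because reduction is injective on $N$-th roots of unity.
The exponents $n_i$ will be squares.

\begin{proposition}[Sums of squares]\label{squares}
  Let $M$ be a positive multiple of $12$ and $r=2M$. For every $N\geq 1$ there are integers
  $b_1,\ldots,b_r$, prime to $N$ and congruent to $1$ modulo $M$, with
  $b_1^2+\cdots+b_r^2\equiv 0\pmod N$.
\end{proposition}

\begin{proof}
  It suffices to solve $\sum b_i^2=0$ in units of $\Z_l$ lying in $1+M\Z_l$, for each prime $l$. If
  $l\mid M$, every element of $1+2M\Z_l$ is the square of an element of $1+M\Z_l$. So we can take
  $b_1=\cdots=b_{r-1}=1$ and $b_r^2=1-2M$. If $l\nmid M$, then $l\geq 5$. By the Cauchy-Davenport
  theorem, the sums of $r$ non-zero squares in $\F_l$ take at least $\min(l,\,r(l-3)/2+1)=l$ values.
  Hensel's lemma finishes the proof.
\end{proof}

Let $F$ be a field with a non-archimedean absolute value, $F'$ an algebraically closed extension of
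$F$ and $E/F$ an elliptic curve with $|j(E)|>1$. We say that $E$ {\it has level $M$} if, for every
$N$ invertible in $F$, the image of $\Aut(F'/F)$ in $\GL(E[N])/\{\pm1\}$ contains all elements of
determinant $1$ which are congruent to the identity modulo $\gcd(M,N)$. We extend the absolute value
to $F'$ and embed $F'$ into a field $K$ as in the previous section.

\begin{proposition}[Periods of the conjugates]\label{conjugates}
  Assume that $E$ has level $M$, where $12\mid M$. Let $C/F'$ be a curve of genus $g\geq 2$ and
  $\pi:E^g\to J$ an isogeny onto its Jacobian. If $F$ has characteristic $0$ and residue
  characteristic $p>0$, assume that $p\nmid\deg\pi$. Then $C_K$ is a $2M$-balanced Mumford curve.
\end{proposition}

\begin{proof}
  The Jacobian has toric reduction, so $C_K$ is a Mumford curve. Write $E_K=\Gm/q^\Z$, put
  $n=\deg\pi$ and fix an $n$-th root $q_n$ of $q$. Let $N$ be the order of $\mu_n(K)$. By our
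  assumptions, $N$ is invertible in $\Kres$.

  Let $\Lambda\subset\Gm^g$ be the preimage of the group scheme $\ker\pi$ and
  $\Lambda_0=\Lambda\cap\mu_n^g$. Then $J_K$ is the quotient of the torus $\Gm^g/\Lambda_0$ by the
  lattice $\Lambda(K)/\Lambda_0(K)$. By the uniqueness of the uniformization \cite{BL}, this lattice
  is $H$. Taking $\log|\cdot|/\log|q|$ in each coordinate, we identify $H$ with a subgroup of
  $\frac1n\Z^g$. So $\gamma'\in H$ is represented by an element
  $$ \xi\cdot q_n^{\,n\gamma'}\in\Lambda(K)\quad\textrm{with}\quad \xi\in\mu_N(K)^g. $$
  Since $\End(E_{F'})=\Z$, the pull-back of the principal polarization to $E^g$ is a symmetric
  matrix $\Phi\in \mathrm{M}_g(\Z)$. Hence the character which the polarization attaches to
  $\gamma\in H$ pulls back to the character $\Phi\gamma\in\Z^g$ of $\Gm^g$, and
  \begin{equation}\label{periodFormula}
    Q(\gamma,\gamma')=\xi^{\Phi\gamma}\cdot q_n^{\,n\langle\gamma',\Phi\gamma\rangle}.
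  \end{equation}
  If $S(\gamma,\gamma')=0$, the second factor is $1$ and $Q(\gamma,\gamma')^N=1$.

  Let $b$ be prime to $N$ and congruent to $1$ modulo $M$. A primitive $N$-th root of unity and
  $q_n^{n/N}$ form a basis of $E[N]$. Choose $\sigma\in\Aut(F'/F)$ acting in this basis as
  $\pm\diag(b,b^{-1})$. The isogeny $\pi^\sigma$ maps $E^g$ onto the Jacobian of $C^\sigma$, and the
  polarization again pulls back to $\Phi$.

  Subgroups are stable under scalars. So the part of $\ker\pi^\sigma$ in $E^g[N]$ is the image of
  the corresponding part of $\ker\pi$ under $\diag(b^2,1)$. If $F$ has characteristic $p$, then $E$
  is ordinary, and the $p$-primary part of $\ker\pi$ is the product of an \'etale and a
  multiplicative group scheme. Both are preserved by $\sigma$, because $\sigma$ acts by scalars on
  the points of $E^g[p^a]$ and on the characters of its connected component.

  Hence, passing from $C$ to $C^\sigma$ changes neither $H$ nor $\Phi$, and it replaces $\xi$ by
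  $\xi^{b^2}$ in (\ref{periodFormula}). Applying this to the integers $b_i$ of Proposition
  (\ref{squares}), we get the curves $C_i$ with $n_i=b_i^2$.
\end{proof}


\section{Bounding the valence}

We need two facts about graphs. The first one says what a vertex of large valence looks like. An
{\it $m$-rose} consists of $m$ circuits through one vertex which have no other point in common
pairwise. An {\it $m$-bundle} consists of $2m$ paths between two distinct vertices which have no
other point in common pairwise.

\begin{proposition}[Roses and bundles]\label{roses}
  Let $m\geq 2$. A connected graph without bridges which has a vertex of valence at least $3m^3$
  contains an $m$-rose or an $m$-bundle.
\end{proposition}

\begin{proof}
  Cut the graph open at this vertex, so that its half-edges end in marked leaves. Every component
  has at least two marked leaves. If there are $m$ components, we get an $m$-rose. Otherwise one
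  component contains a tree with at least $3m^2$ leaves, all of them marked. A vertex of valence at
  least $2m$ in this tree gives an $m$-bundle.

  If there is no such vertex, root the tree at a leaf and take a lowest vertex having two marked
  leaves below it. Join two of these by a path, and delete the vertex and everything below it. This
  removes fewer than $2m$ marked leaves, so it can be repeated $m$ times. The resulting disjoint
  paths close up to an $m$-rose.
\end{proof}

The lattice $(H,S)$ does not determine the graph. The second fact is that it determines the set of
non-zero linear forms $\pm x_e$ on $H$, because the Delaunay decomposition of $(H,S)$ is cut out by
the hyperplanes on which some non-zero $x_e$ takes an integral value, see \cite{OS} or
\cite[\S 3]{CV}. These forms determine which classes are circuits, namely the primitive classes of
minimal support. They also determine whether two classes have a common edge, and they determine the
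homology of the union of the supports of any set of classes.

\begin{proposition}[Bound for the valence]\label{valence}
  If $C$ is $r$-balanced, then every vertex of $\Gamma$ has valence less than $3(2\cdot16^r+1)^3$.
\end{proposition}

\begin{proof}
  Let $m=2\cdot 16^r+1$. By Propositions (\ref{cuts}) and (\ref{roses}) we have to exclude $m$-roses
  and $m$-bundles. Let $\Gamma_i$ be the graph of the curve $C_i$ from Definition (\ref{balanced}).
  We claim that in both cases there are $\gamma_1,\ldots,\gamma_m\in H$ which, in every $\Gamma_i$,
  are circuits meeting pairwise in exactly one fixed set of one or two vertices.

  Suppose that $\gamma_1,\ldots,\gamma_m$ form a rose in $\Gamma$. In $\Gamma_i$ they are circuits
  without common edges, and their union has first Betti number $m$. For $j\neq l$, the reduction of
  $Q(\gamma_j,\gamma_l)$ is the cross ratio of four distinct points, so it is not $1$. Since $n_i$ is
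  prime to $N$, the reduction of $Q_i(\gamma_j,\gamma_l)$ is not $1$ either. Thus the circuits meet
  pairwise in $\Gamma_i$. Two of them meeting twice, or three of them meeting pairwise in different
  vertices, would increase the Betti number. So they form a rose in $\Gamma_i$.

  Suppose that $P_1,\ldots,P_{2m}$ form a bundle in $\Gamma$. Let $P'_j$ be the set of edges $e$ of
  $\Gamma_i$ such that $\pm x_e$ restricts to the coefficient of $P_j$ on the homology of the bundle.
  Any two of the disjoint sets $P'_j$ form a circuit. Any three of them form a graph of Betti number
  $2$ with three circuits, that is, a theta graph. So the $P'_j$ form a bundle in $\Gamma_i$, and
  $\gamma_j=P_{2j-1}-P_{2j}$ proves the claim.

  Now choose coordinates in which all half-edges are finite points. By Proposition
  (\ref{leading})(4), for $j\neq l$ the reduction of $Q_i(\gamma_j,\gamma_l)$ is
  $A^{(i)}_{jl}/D^{(i)}_{jl}$, where
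  $$ A^{(i)}_{jl}=\prod_v (a_{l,v}-a_{j,v})(b_{l,v}-b_{j,v}),\qquad
     D^{(i)}_{jl}=\prod_v (a_{l,v}-b_{j,v})(b_{l,v}-a_{j,v}) $$
  and $v$ runs through the one or two common vertices in $\Gamma_i$. We use the same formulas for
  $j=l$. The $m\times m$ matrices $A^{(i)}$ and $D^{(i)}$ are entrywise products of at most four
  matrices of rank at most $2$, so they have rank at most $16$. Moreover, $A^{(i)}_{jj}=0$ and
  $D^{(i)}_{jj}\neq 0$.

  Since $N$ divides $n_1+\cdots+n_r$, we have $\prod_i Q_i(\gamma_j,\gamma_l)=1$ for $j\neq l$.
  Therefore
  $$ \Big(\prod_{i=1}^r D^{(i)}_{jl}-\prod_{i=1}^r A^{(i)}_{jl}\Big)_{j,l} $$
  is an invertible diagonal matrix of size $m$. But its rank is at most $2\cdot 16^r<m$.
\end{proof}


\section{Coverings of annuli}

In this section we show that, on a curve with discrete periods, a covering of an annulus of given
degree cannot contain a long row of circuits.

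\begin{definition}[Strips and beads]
  A {\it strip of degree $d$} is an open subset $X\subset C$ together with a finite morphism $w$ of
  degree $d$ from $X$ onto an open annulus centered at $0$. We put $h=\log|w|$ and $X_I=h^{-1}(I)$
  for an interval $I$. The {\it number of beads} of $X$ is the largest number of pairwise disjoint
  compact intervals $I$ such that $X_I$ contains a circuit.
\end{definition}

Strips need not be connected. If we cut the range of $h$ at $m$ points, the pieces together lose at
most $m$ beads. Conversely, a strip with $n_1+\cdots+n_m$ beads can be cut into consecutive pieces
with at least $n_1,\ldots,n_m$ beads, and the cuts can avoid any finite set.

Let $\eta_s$ be the point of the skeleton of the annulus where $\log|w|=s$. The function $h$ is
locally constant outside the preimage of the skeleton, and its slopes are at most $d$ in absolute
value. A segment of the skeleton can be lifted through any point above it, and a lift is not longer
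than the segment. For an analytic function $f$ on $X$ we put
$$ \varphi_f(s)=\max\big\{\log|f(z)|\ \big|\ w(z)=\eta_s\big\}. $$
If $T^d+c_1T^{d-1}+\cdots+c_d$ is the characteristic polynomial of $f$ over the annulus, then
$\varphi_f(s)=\max_j\frac1j\log|c_j(\eta_s)|$. So for $f\neq 0$, {\it the function $\varphi_f$ is
convex and piecewise affine with slopes in $\frac{1}{d!}\Z$}. We write $f\approx f'$ on a set if $f'$
is invertible and $|f/f'-1|<1$ at each of its points.

\begin{proposition}[Strips of least degree]\label{monomial}
  Assume that all strips of degree less than $d$ in $C$ have fewer than $n_0$ beads. Let $X$ be a
  strip of degree $d$ with at least $dn_0$ beads. Then $X$ is connected. If $\varphi_f$ is affine,
  then $f\approx cw^m$ for some $c\in K^*$ and $m\in\Z$.
\end{proposition}

\begin{proof}
  There are at most $d$ components and each of them is a strip. One of them has at least $n_0$
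  beads, so it has degree $d$ and equals $X$.

  Write the slope of $\varphi_f$ as $m/e$ in lowest terms, with $e\geq 1$. Choose $c$ such that
  $f_1=f^e/(cw^m)$ has $\varphi_{f_1}=0$. The coefficients of the characteristic polynomial of $f_1$
  are bounded by $1$ on an open annulus, so each is congruent to a constant. Hence at every point of
  $X$ the function $f_1$ is congruent to a root of one fixed polynomial over $\Kres$. Since $X$ is
  connected, the root is always the same, and since $\varphi_{f_1}=0$, it is not zero. After changing
  $c$ we have $f^e\approx cw^m$.

  Choose integers with $\alpha m+\beta e=1$ and put $w'=f^\alpha w^\beta$. Then $w'^{\,e}\approx c'w$
  for some constant $c'$. So $w'$ makes $X$ a strip of degree $d/e$ with the same beads, and therefore
  $e=1$.
\end{proof}

\begin{proposition}[Removing monomials]\label{removing}
  Let $f$ be an analytic function on a strip $X$ and $\Sigma\subset\Z$ a finite set. There is a
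  Laurent polynomial $P$ with exponents in $\Sigma$ such that $f'=f-P(w)$ has the following
  properties.
  \begin{enumerate}
    \item $\varphi_{f'}\leq\varphi_f$.
    \item There is no non-empty open interval $I$ such that $f'\approx cw^m$ on $X_I$ with $c\in K^*$
      and $m\in\Sigma$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Order the functions $\varphi_{f-P(w)}$ pointwise. Consider a chain of such functions $\varphi_i$,
  belonging to polynomials $\sum_m c_{i,m}w^m$. If $\varphi_j\leq\varphi_i$, then
  $$ |c_{j,m}-c_{i,m}|\leq \rho_{i,m}:=\inf_s\, \exp\big(\varphi_i(s)-ms\big). $$
  So for each $m$ the closed balls with centers $c_{i,m}$ and radii $\rho_{i,m}$ are nested. They
  have a common point $c_m$, since $K$ is spherically complete, and $\sum c_mw^m$ gives a lower bound
  for the chain. By Zorn's lemma there is a minimal element $\varphi_{f'}\leq\varphi_f$.

  If $f'\approx cw^m$ on $X_I$, then $\log|c|+ms\leq\varphi_{f'}(s)$ for all $s$ by convexity. So
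  subtracting $cw^m$ increases $\varphi_{f'}$ nowhere and decreases it on $I$. For $m\in\Sigma$ this
  contradicts the minimality.
\end{proof}

\begin{theorem}[Bound for the beads]\label{beads}
  For every $d$ there is a number $n(d)$ such that a strip of degree at most $d$ in a Mumford curve
  with discrete periods has fewer than $n(d)$ beads.
\end{theorem}

\begin{proof}
  A strip of degree $1$ is an annulus and has no beads. Let $d\geq 2$, assume that $n_0=n(d-1)$
  exists, and let $X$ be a strip of degree $d$ with many beads. Here and below, ``many'' means more
  than a sufficiently large number depending only on $d$. We will pass to a part of $X$ a bounded
  number of times, keeping many beads each time, and arrive at a contradiction.

  We call an open interval $I$ {\it rich} if $X_I$ has at least $dn_0$ beads, and we put
  $G_I=\Gamma\cap X_I$. For rich $I$ the set $X_I$ is connected by Proposition (\ref{monomial}). So
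  is $G_I$, because an arc in $C$ with both ends on $\Gamma$ lies in $\Gamma$. In particular, no
  segment of an edge crosses a rich interval, since it would be a whole component of $G_I$.

  \medskip
  {\it Step 1: Preparing the strip.} Set aside a rich interval at each end of the range of $h$, and
  let $I_0$ be the open interval between them. By lifting the skeleton we see that every point above
  $\eta_s$ with $s\in I_0$ lies on an arc joining a point of $\Gamma$ in the left end piece to one in
  the right end piece. So it lies in $\Gamma$. It follows that $X_{I_0}=\tau^{-1}(G_{I_0})$ and that
  $h$ factors through $\tau$ there. For all but finitely many $s\in I_0$, the level $h=s$ meets
  $\Gamma$ in at most $d$ points, which are inner points of edges where $h$ has non-zero slope. All
  cuts in Steps 1 and 2 are made at such levels.

  Call an edge {\it separating} if one of its inner points lies above $I_0$ and separates the two end
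  pieces in $\Gamma\cap X$. The part between two separating edges is attached to the rest of $\Gamma$
  only by them, so they are in series. By Proposition (\ref{cuts}) there are at most two separating
  edges. Cut $I_0$ into five parts with many beads. An edge meets at most two of these, so one part
  $I_1$ meets no separating edge.

  Put $L=13d^2\cdot d!$ and cut $I_1$ into $2L+1$ parts with many beads. Let $(s_0,s_4)$ be a
  shortest one and $\lambda=s_4-s_0$. Replacing $w$ by $1/w$ if necessary, we may assume that at
  least $L$ parts lie to its right. So we can choose $s_5\in I_1$ to the right of $s_4$ whose
  distances from $s_4$ and from the right end of $I_1$ are both at least $L\lambda/3$. Finally, choose
  $s_0<s_1<s_2<s_3<s_4$ such that the first three of these intervals are rich and $(s_3,s_4)$ has many
  beads.

  \medskip
  {\it Step 2: The region $R$.} No inner point of an edge above $(s_1,s_2)$ disconnects
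  $G_{[s_0,s_3]}$. Indeed, if the connected sets $G_{(s_0,s_1)}$ and $G_{(s_2,s_3)}$ were on different
  sides of it, the edge would be separating. If they were on the same side, it would be a bridge of
  $\Gamma$. Hence $G_{(s_1,s_2)}$ lies in a maximal connected subgraph $\Delta$ of $G_{[s_0,s_3]}$
  without bridges.

  A half-edge leaving $\Delta$ is a bridge of $G_{[s_0,s_3]}$. The part behind it avoids
  $G_{(s_1,s_2)}$, and it reaches the level $s_0$ or $s_3$ because $\Gamma$ has no bridge. We call the
  half-edge an {\it exit} in the second case. Let $e_1,\ldots,e_k$ be the exits and
  $v_1,\ldots,v_k\in\Delta$ their origins, which need not be distinct. We have $1\leq k\leq d$. Let
  $R$ be the preimage under $\tau$ of the union of $G_{[s_3,s_5)}$ with the parts behind the exits,
  the origins being excluded. It is open and connected, and it does not meet $\tau^{-1}(\Delta)$.

  A lift of the skeleton above $[s_0,s_4]$ is an arc in $\Gamma$ of length at most $\lambda$. It
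  passes through a vertex above $(s_1,s_2)$, then leaves $\Delta$ by an exit, and then stays in $R$.
  We call it the {\it short arc}.

  For each oriented circuit $\gamma\subset\Delta$, the function $u_\gamma$ is single-valued on $R$. If
  $f$ is a polynomial in these functions with $|f|\leq 1$ on $R$, we continue $f$ along $e_i$ to $v_i$
  and denote its reduction there by $f^{(i)}$. It is regular at the point $e_i$. By Proposition
  (\ref{leading}), the function $u_\gamma^{(i)}$ has degree one if $v_i\in\gamma$ and is constant
  otherwise, and it takes the value $1$ at $e_i$. Choose circuits $\gamma_i\subset\Delta$ through the
  $v_i$ and a general linear combination
  $$ x=\sum_{i=1}^k c_i\,(u_{\gamma_i}-1),\qquad c_i\in K^\circ. $$
  Then $|x|<1$ on $R$, and each $x^{(i)}$ has degree at most $d$ and a simple zero at $e_i$. Let
  $[f]_i\in\Kres[[T]]$ be the expansion of $f^{(i)}$ in the parameter $T=x^{(i)}$.

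  \medskip
  {\it Step 3: The function $x$ is a new coordinate.} We form $\varphi_x$ on $X_{(s_3,s_5)}$. By
  Proposition (\ref{removing}) we may subtract a constant of absolute value less than $1$ from $x$,
  so that $x\approx c$ holds above no subinterval. For $s\in(s_3,s_4]$ put
  $$ Z_s=\big\{z\in R\setminus X_{[s,s_5)}\ \big|\ \log|x(z)|>\varphi_x(s)\big\}. $$
  The boundary of $R\setminus X_{[s,s_5)}$ consists of the $v_i$ and of points above $\eta_s$. Along
  each exit, $\log|x|$ tends to $0$ with slope one. So $x$ is a finite map of degree $k$ from $Z_s$
  onto the annulus $\varphi_x(s)<\log|T|<0$. In particular, the slopes of $\log|x|$ on $Z_s$ are at
  most $d$ in absolute value. Following the short arc, we get
  \begin{equation}\label{depth}
    \varphi_x(s)\geq -d\lambda\qquad\textrm{for } s\in(s_3,s_4].
  \end{equation}
  If $\varphi_x$ decreases just to the left of $s$, then the maximum defining it is attained there on
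  a lift of the skeleton which lies in $Z_s$. So the slopes of $\varphi_x$ on $(s_3,s_4)$ are at least
  $-d$.

  For an upper bound we use the following observation.
  \begin{quote}
    $(*)$\quad If $|f|\leq 1$ on $R$ and $\varphi_f(s)\geq-4d^2\lambda$ for some $s\in(s_3,s_4)$, then
    the slopes of $\varphi_f$ at $s$ are not positive.
  \end{quote}
  Indeed, $\varphi_f$ is convex and not positive on $(s_3,s_5)$, so these slopes are at most
  $4d^2\lambda/(L\lambda/3)<1/d!$.

  Thus $\varphi_x$ has at most $d\cdot d!+1$ affine pieces on $(s_3,s_4)$. Let $I$ be one with many
  beads. By Proposition (\ref{monomial}) we have $x\approx cw^m$ on $X_I$. Here $m\leq 0$ by $(*)$ and
  $m\neq 0$ by our normalization. Let $Z=Z_s$ for the right end $s$ of $I$. Then $X_I\subset Z$, and
  $x$ maps $X_I$ onto an annulus with degree $|m|d$. So $|m|d\leq k\leq d$, which means that $m=-1$ and
  $k=d$. Hence $(Z,x)$ is a strip of degree $d$, and $X_I$ is the full preimage in $Z$ of a
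  subannulus.

  \medskip
  {\it Step 4: A second function.} We claim that there is a function $y$ on $R$ with $|y|\leq 1$ such
  that the $y^{(i)}$ have degree at most $2$ and the expansions $[y]_i$ are not all equal. If some
  $u_\gamma$ has this property, we are done. So assume that $[u_\gamma]_i$ is independent of $i$ for
  all circuits $\gamma\subset\Delta$. Then
  \begin{quote}
    $(**)$\quad a circuit in $\Delta$ which contains one of the $v_i$ contains all of them.
  \end{quote}
  Moreover, for $i\neq j$ there is an isomorphism between the projective lines at $v_i$ and $v_j$
  which matches $u_\gamma^{(i)}$ with $u_\gamma^{(j)}$ for all $\gamma$. It maps $e_i$ to $e_j$, and it
  maps the outgoing half-edge at $v_i$ of any oriented circuit to its outgoing half-edge at $v_j$.

  We first show that each $v_i$ has valence two in $\Delta$. Suppose not, and choose $j\neq i$, which
  is possible as $k=d\geq 2$. If $v_j=v_i$, the isomorphism fixes three points, so that $e_i=e_j$,
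  which is absurd. If $v_j\neq v_i$, take an oriented circuit through $v_i$. Since $\Delta$ has no
  bridge, a third half-edge at $v_i$ starts a path in $\Delta$ which meets the circuit only in its
  ends. By $(**)$ the path ends at $v_j$. Following the circuit from $v_i$ to $v_j$ and returning along
  the path, we get a circuit with the same outgoing half-edge at $v_i$ but a different one at $v_j$.
  This is again absurd.

  The {\it chain} of $v_i$ is the maximal path in $\Delta$ through $v_i$ whose inner vertices have
  valence two in $\Delta$. Vertices above $(s_1,s_2)$ have valence at least three in $\Delta$, and no
  edge crosses $(s_1,s_2)$. So the inner vertices of a chain lie above $(s_2,s_3)$. They are origins,
  and all their half-edges outside $\Delta$ are exits.

  Let $t>0$ be the least length of a segment of a chain which joins an origin to an end of that chain.
  The short arc contains such a segment, so $t\leq\lambda$. Say that $t$ is attained by $v_1$ and the
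  end $a$. Let $\gamma_0\subset\Delta$ be a circuit through $v_1$, oriented so that it runs along this
  segment from $a$ to $v_1$. A third half-edge of $\Delta$ at $a$ starts a path which returns to
  $\gamma_0$. Together with a possibly trivial arc of $\gamma_0$, it gives a circuit
  $\gamma\subset\Delta$ which contains $a$ but not $v_1$. By $(**)$ it contains no origin.

  A path from $\gamma$ to $R$ either runs through a chain from one of its ends to an origin, or it
  crosses the part of $I_1$ to the right of $s_5$. In the second case its length is at least
  $L\lambda/(3d)>t$. So $R$ has distance at least $t$ from $\gamma$, and a path of length $t$ from an
  origin to $\gamma$ is a segment of its chain. Put $y=(u_\gamma-1)/\varpi$ with $|\varpi|=e^{-t}$. By
  Proposition (\ref{leading}) we have $|y|\leq 1$ on $R$ and
  $$ y^{(i)}=\alpha_i\,z_i+\beta_i\,z_i^{-1}+\textrm{constant},\qquad z_i=u_{\gamma_0}^{(i)}. $$
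  Here $\alpha_i\neq 0$ if and only if the chain of $v_i$, followed backwards along $\gamma_0$, ends on
  $\gamma$ after length $t$. In particular, $\alpha_1\neq 0$.

  Suppose that $[y]_1=[y]_2$, so that $\alpha_1=\alpha_2$. If $v_1=v_2$, then $y^{(1)}-y^{(2)}$ is
  constant, while $z_1/z_2$ is a constant different from $1$ because $e_1\neq e_2$. This contradicts
  $\alpha_1=\alpha_2$. If $v_1\neq v_2$, then the two chains are different, since both origins have
  distance $t$ from the backward end. Let $a'\in\gamma$ be the backward end of the chain of $v_2$. Then
  $\gamma_0$ passes through $a,v_1,a',v_2$ in this order. Its arc from $a$ to $a'$, closed up along
  $\gamma$, contains a circuit through $v_1$ which misses $v_2$. This contradicts $(**)$ and proves the
  claim.

  Choose $i,j$ with $[y]_i\neq[y]_j$. The function fields of the lines at $v_i$ and $v_j$ embed into
  $\Kres((T))$ as extensions of $\Kres(T)$ of degree at most $d$. In their compositum, $[y]_i$ and
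  $[y]_j$ are functions of degree at most $2d$. Therefore
  \begin{equation}\label{contact}
    \mathrm{ord}_T\big([y]_i-[y]_j\big)\leq 4d.
  \end{equation}

  \medskip
  {\it Step 5: The contradiction.} Apply Proposition (\ref{removing}) to the strip $(Z,x)$, the
  function $y$ and $\Sigma=\{0,\ldots,4d\}$. We get a function $f=y-P(x)$ with $|f|\leq 1$ on $Z$. Since
  $|x|$ comes arbitrarily close to $1$ on $Z$, the polynomial $P$ has coefficients in $K^\circ$. So $f$
  is defined and bounded by $1$ on all of $R$.

  Let $\psi$ be the function $\varphi_f$ formed with respect to the strip $(Z,x)$. By (\ref{contact}),
  one of $[f]_i$ and $[f]_j$ has order at most $4d$. Hence $4d\sigma\leq\psi(\sigma)\leq 0$ for
  $\sigma<0$ close to $0$. By convexity, all slopes of $\psi$ are at most $4d$, and
  $\psi(\sigma)\geq 4d\sigma$ for all $\sigma$.

  We return to the coordinate $w$. On $X_I$ we have $x\approx c/w$, so that
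  $\varphi_f(s)=\psi(\varphi_x(s))$ for $s\in I$. Thus the slopes of $\varphi_f$ on $I$ are at least
  $-4d$, and $\varphi_f\geq-4d^2\lambda$ on $I$ by (\ref{depth}). By $(*)$ the slopes are not positive.
  So $\varphi_f$ has at most $4d\cdot d!+1$ affine pieces on $I$, and one of them is rich. Above that
  piece, Proposition (\ref{monomial}) gives $f\approx c'x^m$ with $0\leq m\leq 4d$. This contradicts the
  choice of $P$.
\end{proof}


\section{Bounding the genus}

It remains to find a strip of bounded degree with many beads. In this section we assume that all
vertices of $\Gamma$ have valence at most $\kappa$. For $U\subset C$ we denote by $b(U)$ the first
Betti number of $U\cap\Gamma$. Removing a point from $U$ lowers it by at most $\kappa$.

\begin{proposition}[Coverings of a disc]\label{disc}
  Let $x$ be a finite morphism of degree at most $k$ from an open subset $U\subset C$ onto the open
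  unit disc, and put $c=4k\kappa$.
  \begin{enumerate}
    \item If $b(U)\geq c$, there is an open disc $D$ with $c\leq b(x^{-1}D)<c^2$.
    \item If $b(U)\geq c^{\,n+1}$, then $U$ contains a strip of degree at most $k$ with at least $n$
      beads.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We abbreviate $b(x^{-1}D)$ to $b(D)$. Let $D$ be an open disc with $b(D)\geq c$. Since $\Gamma$ has
  only finitely many circuits, there is a closed disc $D^*\subset D$ of least radius with
  $b(D^*)\geq b(D)/2$. Each residue disc $D'$ of $D^*$ has $b(D')<b(D)/2$. There are at most $k$ points
  above the Gauss point of $D^*$, and at most $k\kappa$ directions of $\Gamma$ at these points. So at
  most $k\kappa$ residue discs have a preimage meeting $\Gamma$, and their Betti numbers add up to at
  least $b(D)/2-k\kappa\geq b(D)/4$. Hence there is an open disc $D'\subset D$ with
  $$ b(D)/c\leq b(D')<b(D)/2. $$
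  Repeating this step gives (1).

  Choose an open disc $D''$ and a closed disc $\overline{D}$ with $D''\subset\overline{D}\subset D'$
  and $b(D'')=b(D')$. Then
  $$ b(D\setminus\overline{D})\geq b(D)-b(\overline{D})-k\kappa>0. $$
  So there is a circuit above the open annulus $D\setminus\overline{D}$, and we can continue with
  $D''$. After $n$ steps we have $n$ disjoint annuli of this kind around a common center $a$. The
  function $x-a$ gives the strip in (2).
\end{proof}

\begin{theorem}[Bound for the genus]\label{genus}
  Let $C$ be a Mumford curve with discrete periods whose graph has valence at most $\kappa$. Then the
  genus of $C$ is bounded in terms of $\kappa$ alone.
\end{theorem}

\begin{proof}
  We use the Moore bound \cite{AHL} in the following form. There is an absolute constant $c_0$ such
  that a graph with $V$ vertices and average valence at least $5/2$ has a circuit with at most
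  $c_0\log(2V)$ edges.

  Let $\gamma$ be a circuit of $\Gamma$ with the least number $\nu$ of edges, and put $k=\kappa\nu$.
  Since $\Gamma$ has fewer than $2g$ vertices, $\nu\leq c_0\log(4g)$. At most $k$ half-edges leave
  $\gamma$. So $\Gamma\setminus\gamma$ has a component whose preimage $U$ under $\tau$ satisfies
  \begin{equation}\label{component}
    b(U)\geq (g-1-k)/k.
  \end{equation}
  The function $x=u_\gamma-1$ is single-valued on $U$ and $|x|<1$. Along each half-edge leading from
  $U$ to $\gamma$, the function $\log|x|$ tends to $0$ with slope one, by Proposition
  (\ref{leading})(1). Hence $x$ is a finite morphism of degree at most $k$ onto the open unit disc.

  We first bound $\nu$. If $g$ is large in terms of $\kappa$, then $b(U)\geq c=4k\kappa$. Take a disc
  $D$ as in Proposition (\ref{disc})(1) and consider the graph formed by the vertices and the whole
  edges of $\Gamma$ which lie in $x^{-1}D$. Let $V$ be its number of vertices and $b$ its Betti number,
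  so that $c\leq b<c^2$. Then $V\geq 2b/\kappa\geq 8k$. The set $x^{-1}D$ has at most $k$ ends, so the
  valences in this graph add up to at least $3V-k\geq 5V/2$. This implies $b\geq V/4$, and the Moore
  bound gives
  $$ \nu\leq c_0\log(8c^2)=c_0\log(128\,\kappa^4\nu^2). $$
  Thus $\nu$ and $k$ are bounded in terms of $\kappa$.

  By Proposition (\ref{disc})(2) and Theorem (\ref{beads}) we have $b(U)<c^{\,n(k)+1}$. Now
  (\ref{component}) bounds $g$.
\end{proof}


\section{Conclusion}

Proposition (\ref{valence}) and Theorem (\ref{genus}) combine to the following statement, in which
the bound does not depend on the field $K$.

\begin{corollary}[Balanced curves have bounded genus]\label{balancedBound}
  For every $r$ there is a number $B_r$ such that an $r$-balanced Mumford curve has genus at most
  $B_r$. \qed
\end{corollary}

To deduce the theorems of the introduction, we only have to know the level of $E$.

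\begin{proof}[Proof of Theorem (\ref{theorem1})]
  We may assume that $g\geq 2$. Let $F_0$ be the prime field and choose a model of $E$ over
  $F=F_0(j)$. Give $F$ an absolute value which is trivial on $F_0$ and has $|j|>1$. Its residue
  characteristic is the characteristic of $F$. For $N$ invertible in $F$, the image of the Galois
  group in $\GL(E[N])/\{\pm1\}$ contains $\SL_2(\Z/N\Z)/\{\pm1\}$. This is classical in characteristic
  zero and due to Igusa \cite{Igusa} in general. Automorphisms of $\overline{F}$ extend to any
  algebraically closed field containing it, so $E$ has level $12$. By Proposition (\ref{conjugates})
  the curve is $24$-balanced, and we may take $B=B_{24}$.
\end{proof}

\begin{proof}[Proof of Theorem (\ref{theorem2})]
  Give the number field the absolute value of a place above $p$ with $|j|>1$. Since $j$ is not
  integral, $E$ has no complex multiplication. By Serre's theorem \cite{Serre72}, the image of the
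  Galois group in $\GL_2(\widehat{\Z})$ is open. So $E$ has level $M$ for some multiple $M$ of $12$. By
  Proposition (\ref{conjugates}) and Corollary (\ref{balancedBound}), we may take $B(E)=B_{2M}$.
\end{proof}

Note that $B(E)$ depends only on $M$, and not on $p$ or on the height of $E$. The assumption
$p\nmid\deg\pi$ serves to exclude periods which are roots of unity of $p$-power order. These are
congruent to $1$, and in their presence the functions $u_\gamma$ need not be single-valued.

We close with a consequence for endomorphism algebras. In every characteristic, the matrix algebra
$\mathrm{M}_g(\Q)$ is the endomorphism algebra of a principally polarized Abelian variety of dimension
$g$, namely of $E^g$ with $j(E)$ transcendental.

\begin{corollary}[An algebra which does not occur]
  If $g>B$, then no curve of genus $g$ over an algebraically closed field of positive characteristic
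  has a Jacobian $J$ with $\End(J)\otimes\Q\cong\mathrm{M}_g(\Q)$.
\end{corollary}

\begin{proof}
  Such a Jacobian is isogenous to $E^g$ for an elliptic curve with $\End(E)=\Z$. Elliptic curves over
  $\overline{\F}_p$ have larger endomorphism rings, so $j(E)$ is transcendental and Theorem
  (\ref{theorem1}) applies.
\end{proof}


\end{document}
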